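\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\ip#1{\langle #1\rangle}
\def\nm#1{\lVert #1\rVert}
\def\Rin{R_{\rm in}}
\def\Rout{R_{\rm out}}

\begin{document}

\title[Thresholds for Infinite Spin]{Thresholds for infinite spin in the $n$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The infinite spin problem asks whether a normalized configuration which approaches the set of central configurations can keep turning forever. Moeckel and Montgomery excluded this for planar total collision at an isolated central configuration. Wang and Yu excluded it for all collisions and for parabolic escape of individual bodies. We extend these theorems by replacing the bodies with clusters having arbitrary internal dynamics. The normalized configuration has finite arclength whenever the squared relative size of the clusters has a decreasing majorant which is integrable in logarithmic time. This condition is sharp, and it is automatic for escaping binaries. A single triple can destroy convergence: we construct a solution of the Newtonian nine-body problem in space which does have infinite spin.
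\end{abstract}

\maketitle

\section{Introduction}
Let $n$ masses $m_i>0$ have positions $q_i\in\R^d$. Using the mass inner product $\ip{v,w}=\sum m_i\,v_i\cdot w_i$ to define norms and gradients, Newton's equations read
$$\ddot q=\nabla U(q),\qquad U(q)=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|}.$$
A configuration is a {\em central configuration}, or CC, if $\nabla U(q)=-\lambda q$ for some $\lambda>0$. Every rotation of a CC is again a CC. A normalized configuration $q/\nm q$ might therefore approach the set of CCs and still have no limit, because it never stops turning. This is called {\em infinite spin}.

Moeckel and Montgomery \cite{MM} proved that a planar total collision whose shape tends to an isolated CC has no infinite spin. They did so by showing that the shape curve has finite arclength. Their method was carried over to partial collisions and parabolic motions \cite{GSZ,WY1} and to higher dimensions \cite{PZ,YZ}. The strongest result we know is that of Wang and Yu \cite{WY2}. They obtain finite arclength for every collision and every parabolic subsystem, in all dimensions and with no isolation hypothesis.

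In all of these theorems, every mutual distance in the subsystem has the same order, $(T-t)^{2/3}$ or $t^{2/3}$. At a collision this is automatic \cite{Sp}, but as $t\to\infty$ it is a real restriction. According to Marchal and Saari \cite{MS}, a solution of diameter $O(t)$ satisfies $q_i=V_it+O(t^{2/3})$ for some constant vectors $V_i$. The bodies sharing one velocity $V_i$ may include binaries or larger clusters, and then it is the centers of the clusters which are expected to approach a CC. Our aim is to find out when these centers can spin.

\begin{definition}
Let $q(t)$, $t_0\le t<T\le\infty$, be a solution. Put $\sigma=T-t$ if $T<\infty$ and $\sigma=t$ if $T=\infty$, and let $\tau=|\log\sigma|$. Divide a set $K$ of bodies into at least two clusters. Let $Q(t)$ be the configuration of the centers of mass of the clusters, relative to that of $K$, each center carrying the mass of its cluster. Let $\Rin$ be the largest diameter of a cluster and $\Rout\le\infty$ the distance from $K$ to the remaining bodies. Set
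$$x=\frac{Q}{\sigma^{2/3}},\qquad \eta=\Big(\frac{\Rin}{\sigma^{2/3}}\Big)^2+\Big(\frac{\sigma^{2/3}}{\Rout}\Big)^3.$$
We call $K$ {\em clustered} if, as $t\to T$, the mutual distances in $x$ stay between two positive constants and $\eta\to0$.
\end{definition}

\begin{theorem}\label{th_no}
Let $K$ be clustered and assume one of the following.
\begin{itemize}
\item[(a)] $\eta\le\bar\eta(\tau)$, where $\bar\eta$ is nonincreasing and $\int^\infty\bar\eta\,d\tau<\infty$.
\item[(b)] $T=\infty$, $\Rout\ge ct$ with $c>0$, and no cluster has more than two bodies.
\end{itemize}
Then $x$ and $Q/\nm Q$ have finite arclength as $t\to T$, and each converges to a single CC.
\end{theorem}

The theorems of \cite{MM} and \cite{WY2} are the case in which every cluster is a single body and $\eta$ decays exponentially in $\tau$. Indeed, $\eta=O(e^{-2\tau})$ at a collision and $\eta=O(e^{-\tau})$ for a parabolic subsystem. What is new in Theorem~\ref{th_no} is the admission of clusters. When $\Rout\ge ct$, for instance, they may move internally in any way at all, provided that $\Rin=O(t^{2/3}(\log t)^{-s})$ for some $s>1/2$.

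One might expect the hypotheses (a) and (b) to be unnecessary. Our second theorem shows that they cannot be dropped.

\begin{theorem}\label{th_yes}
There are nine masses with the following property. Let $\eta_0(\tau)>0$ be any $C^1$ function which decreases to zero and satisfies $\eta_0'/\eta_0\to0$. Then the nine-body problem in $\R^3$ has a collision-free solution on some interval $[t_0,\infty)$, clustered into one triple and six single bodies, such that
$$\eta=O(\eta_0),\qquad x(\tau)=R(\theta(\tau))\,(a+o(1)).$$
Here $a$ is a CC in the horizontal plane, $R(\theta)$ is rotation about the vertical axis, and $\theta$ is continuous. Moreover:
\begin{itemize}
\item[(i)] $Q/\nm Q$ has infinite arclength if and only if $\int^\infty\eta_0\,d\tau=\infty$.
\item[(ii)] $\theta$ converges if $\int^\infty\eta_0^2\,d\tau<\infty$, and $|\theta|\to\infty$ otherwise.
\end{itemize}
\end{theorem}

Thus the integral in (a) is the exact threshold for finite arclength, and ``two'' in (b) cannot be replaced by ``three''. With $\eta_0=\tau^{-1/2}$, the triple has diameter $O(t^{2/3}(\log t)^{-1/4})$, and the limit set of the normalized configuration is an entire circle of CCs. To our knowledge, this is the first example of infinite spin for Newton's equations. Proposition~\ref{prop_L2} shows that the integral in (ii) is the exact threshold for spin when the CC is nondegenerate and the centers have bounded angular momentum. We do not determine the threshold for spin without those assumptions, and we have no planar example.

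The spin comes from the falling cat effect, which the appendix of \cite{MM} illustrates with curves that are not required to solve Newton's equations. We obtain true solutions by letting the triple oscillate as in the work of Sitnikov, Alekseev and Moser \cite{Si,Al,Mo}, with excursions of prescribed heights. Its quadrupole field drives the shape around loops of diameter about $\eta_0$. Each loop turns the configuration through an angle of order $\eta_0^2$.

The proof of Theorem~\ref{th_no} uses the \L ojasiewicz inequality, as in \cite{MM}, together with the Lyapunov function of Haraux and Jendoubi \cite{HJ}, as in \cite{WY2}. Damped gradient systems with forcing that decays like a power were treated earlier by Chill and Jendoubi \cite{CJ}. We use a dyadic argument to reach the borderline condition (a).

\section{Clustered Subsystems and Finite Arclength}
Primes denote derivatives with respect to $\tau$. From now on $U$ is the potential of the cluster centers, and
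$$\Phi(x)=U(x)+\tfrac19\nm x^2.$$
The critical points of $\Phi$ are the CCs with $\lambda=2/9$.

Expand the force between two clusters about their centers. The linear terms cancel, so it differs from the force between point masses by $O(\Rin^2\sigma^{-8/3})$. The field of the bodies outside $K$ affects $Q$ only through its variation across $K$, which is $O(\sigma^{2/3}\Rout^{-3})$. Hence $\ddot Q=\nabla U(Q)+O(\eta\sigma^{-4/3})$. Substituting $Q=\sigma^{2/3}x$ gives
\begin{equation}\label{eq_x}
x''+\gamma x'=\nabla\Phi(x)+g,\qquad \nm g\le C\eta,
\end{equation}
where $\gamma=1/3$ if $T=\infty$ and $\gamma=-1/3$ if $T<\infty$. Put
$$G=\nm{x'}^2+\nm{\nabla\Phi(x)}^2.$$

\begin{lemma}\label{lem_length}
If $\int^\infty\eta^2d\tau<\infty$, then $G$ is integrable and tends to zero. If (a) holds, then $\int^\infty\nm{x'}\,d\tau<\infty$.
\end{lemma}
\begin{proof}
The curve $x$ stays in a compact set of collision-free configurations. So $x'+\gamma x$ has bounded derivative and bounded integrals over unit intervals. It is therefore bounded, and so are $x'$ and $x''$. For a small $\epsilon>0$ let
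$$\Lambda_0=\operatorname{sgn}(\gamma)\big(\tfrac12\nm{x'}^2-\Phi(x)\big)-\epsilon\ip{\nabla\Phi(x),x'}.$$
By \eqref{eq_x} and Young's inequality,
\begin{align*}
\Lambda_0'&=-\tfrac13\nm{x'}^2-\epsilon\nm{\nabla\Phi}^2-\epsilon D^2\Phi(x',x')+\epsilon\gamma\ip{\nabla\Phi,x'}+\ip{g,\operatorname{sgn}(\gamma)x'-\epsilon\nabla\Phi}\\
&\le-cG+C_1\eta^2.
\end{align*}
Since $\Lambda_0$ is bounded, $G$ is integrable and $\Lambda_0$ converges. Since $G$ is Lipschitz, $G\to0$. It follows that $\Phi(x)$ has a limit $\Phi_\infty$ and that the limit set of $x$ consists of critical points.

Now assume (a). Apply the \L ojasiewicz inequality \cite{Loj} at finitely many points of the compact limit set. This gives $\alpha\in(1,2)$ such that $|\Phi(x)-\Phi_\infty|^\alpha\le C\nm{\nabla\Phi(x)}^2$ for large $\tau$. Let
$$\Gamma(\tau)=C_1\int_\tau^\infty\bar\eta^2,\qquad \Lambda=\Lambda_0+\operatorname{sgn}(\gamma)\Phi_\infty+\Gamma.$$
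Then $\Lambda'\le-cG$ and $\Lambda\to0$, so $0\le\Lambda\le CG^{1/\alpha}+\Gamma$ for large $\tau$.

If $\Lambda(2s)>2\Gamma(s)$, then $\Lambda>2\Gamma$ on all of $[s,2s]$, and hence $\Lambda'\le-c\Lambda^\alpha$ there. In either case
$$\Lambda(2s)\le2\Gamma(s)+Cs^{-1/(\alpha-1)}.$$
The Cauchy--Schwarz inequality now gives
$$\int_{2s}^{4s}\nm{x'}\,d\tau\le C\sqrt{s\Lambda(2s)}\le C\sqrt{s\Gamma(s)}+Cs^{-\frac{2-\alpha}{2(\alpha-1)}}.$$
Take $s=2^k$ and sum over large $k$. The last terms form a convergent geometric series. For the others, monotonicity of $\bar\eta$ gives
$$\sum_k\sqrt{2^k\Gamma(2^k)}\le C\sum_k\sum_{j\ge k}2^{(k-j)/2}\,2^j\bar\eta(2^j)\le C\sum_j2^j\bar\eta(2^j),$$
which is finite by Cauchy's condensation test.
\end{proof}

\begin{lemma}\label{lem_two}
If $T=\infty$, every cluster with two bodies has bounded diameter.
\end{lemma}
\begin{proof}
Let $y$ be the relative position of the two bodies, $M$ their total mass, and $r=|y|=o(t^{2/3})$. All other bodies are at distance at least $ct^{2/3}$, so $\ddot y=-My/r^3+O(rt^{-2})$. The energy $E=\frac12|\dot y|^2-M/r$ satisfies
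$$|\dot E|\le Ct^{-2}r|\dot y|\le Ct^{-2}\big(r|E|^{1/2}+r^{1/2}\big)=o(t^{-4/3})|E|^{1/2}+o(t^{-5/3}).$$
Thus $E$ is bounded and has a limit $E_\infty$. If $E_\infty<0$, then $r$ is bounded.

If $E_\infty=0$, then $S(t)=\sup_{s\ge t}|E(s)|$ satisfies $S\le o(t^{-1/3})S^{1/2}+o(t^{-2/3})$, so $E=o(t^{-2/3})$. Consequently, whenever $E_\infty\ge0$,
$$\frac12\frac{d^2}{dt^2}r^2=2E+\frac Mr+O(r^2t^{-2})\ge t^{-2/3}$$
for large $t$. Two integrations contradict $r=o(t^{2/3})$.
\end{proof}

Convergence can also hold without finite arclength. Call a critical point $a$ of $\Phi$ nondegenerate if the kernel of the Hessian is the tangent space of the rotation orbit of $a$.

\begin{proposition}\label{prop_L2}
Let $K$ be clustered, with $T=\infty$ and $\int^\infty\eta^2d\tau<\infty$. Suppose that $Q$ has bounded angular momentum and that $x$ tends to the rotation orbit of a nondegenerate critical point of $\Phi$. Then $x$ converges.
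\end{proposition}
\begin{proof}
Let $\bar x$ be the point of the orbit nearest to $x$. Nondegeneracy gives $\nm{x-\bar x}\le C\sqrt G$, so $\bar x'$ differs by $O(G)$ from the projection of $x'$ to the tangent space of the orbit at $\bar x$. A unit tangent vector there has the form $X\bar x$, with $X$ in a bounded subset of $\mathfrak{so}(d)$. We have
$$\ip{X\bar x,x'}=t^{-1/3}\ip{XQ,\dot Q}+O(G).$$
Hence $\nm{\bar x'}\le C(e^{-\tau/3}+G)$, which is integrable by Lemma~\ref{lem_length}.
\end{proof}

The same proof works within a linear subspace of symmetric configurations, with $SO(d)$ replaced by a closed subgroup preserving that subspace. The solutions constructed below satisfy all the hypotheses in this form, except possibly the one on $\eta^2$.

\section{A Nine-Body Problem and the Spin Angle}
Write $\R^3=\C\times\R$ and consider motions which are symmetric under the half-turn $(y,\zeta)\mapsto(-y,\zeta)$. Six bodies form three pairs $(\pm y_j,\zeta_j)$, each body of the $j$th pair having mass $m_j$. The other three form a triple of total mass $1$ with center $(0,\zeta_0)$, where $\zeta_0=-2\sum m_j\zeta_j$. The configurations $Q$ of these seven centers make up a vector space $\E$. Let $J$ be the generator of $R(\theta)$, a skew-symmetric operator on $\E$. The following fact is proved in the Appendix.

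\begin{proposition}\label{prop_CC}
For suitable $m_1,m_2,m_3>0$, the function $\Phi$ has a critical point $a\in\E$, with $y_j=a_j$ and $\zeta_j=0$, whose Hessian $H:\E\to\E$ has these properties.
\begin{itemize}
\item[(i)] The kernel of $H$ is spanned by $Ja$.
\item[(ii)] The horizontal vector $e\in\E$ with components $e_j=\frac32|a_j|^{-5}a_j$ satisfies $\ip{He,Je}\ne0$.
\end{itemize}
\end{proposition}

Note that $e\perp Ja$. Property (ii) guarantees that periodic forcing in the direction $e$ produces a loop which encloses area.

\begin{lemma}\label{lem_loop}
For large $\omega$, let $\xi_*\perp Ja$ be the periodic solution of
$$\xi_*''+\tfrac13\xi_*'=H\xi_*+(2+\cos\omega\tau)e.$$
Then $\ip{J\xi_*,\xi_*'}$ has nonzero mean.
\end{lemma}
\begin{proof}
Work in $(Ja)^\perp$, where $H$ is invertible. With $B=\omega^2+H$ and $Y=(B^2+\omega^2/9)^{-1}e$, substitution shows that
$$\xi_*=-2H^{-1}e-BY\cos\omega\tau+\tfrac\omega3Y\sin\omega\tau.$$
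The mean is $-\frac{\omega^2}3\ip{JBY,Y}=\frac{\omega^2}3\ip{HY,JY}$. As $\omega\to\infty$ we have $\omega^4Y\to e$, so (ii) applies.
\end{proof}

Fix the masses $m_j$, the configuration $a$ and the frequency $\omega$. We will choose a small $\delta$, then a small $\nu$, and last a large initial time $t_0\ge\nu^{-9}$. Only $t_0$ will depend on $\eta_0$. Constants denoted by $c$, $C$ or $O(\cdot)$ are independent of $\nu$, $t_0$ and $\eta_0$.

Let $\mu=\nu^3$, $2m=1-\mu$ and $\kappa=2m\mu$. The triple consists of two bodies of mass $m$ at $(\pm b,\zeta_0-\mu z)$ and one of mass $\mu$ at $(0,\zeta_0+2mz)$. Write $r=|b|$ and
$$\rho=\rho(z)=\sqrt{z^2+1/4}.$$
Newton's equations consist of \eqref{eq_x}, with $\gamma=1/3$, together with
\begin{equation}\label{eq_inner}
\ddot b=-\frac{mb}{4r^3}-\frac{\mu b}{(r^2+z^2)^{3/2}}+F_b,\qquad
\ddot z=-\frac{z}{(r^2+z^2)^{3/2}}+F_z.
\end{equation}
Here $F_b$ is the horizontal field of the six outer bodies at the binary, and $F_z$ is the difference between their vertical fields at the third body and at the binary.

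Suppose that $x$ is near the circle $\{R(\theta)a\}$, that $r\le2$, and that $|z|\le2\nu t^{2/3}$. The outer field has derivative $O(t^{-2})$ near the triple and is vertical on the axis. So $F_b=O(t^{-2})$ and $F_z=O(\rho t^{-2})$. Since $\rho\le3\nu t^{2/3}$,
\begin{equation}\label{eq_F}
|F_b|\le Ct^{-2},\qquad |F_z|\le C\min(t^{-4/3},\nu^3\rho^{-2}).
\end{equation}

Next expand the potential between the triple and the outer bodies in $(b,z)$. It is even in $b$ and has no linear terms. Its $z^2$ term is $\kappa z^2P(Q)$, where
$$P(Q)=\sum_jm_j\frac{2(\zeta_j-\zeta_0)^2-|y_j|^2}{(|y_j|^2+(\zeta_j-\zeta_0)^2)^{5/2}}.$$
The function $P$ is invariant under $R(\theta)$, and $\nabla P(a)=e$. By homogeneity,
\begin{equation}\label{eq_g}
g=u\,\nabla P(x)+O(t^{-4/3}+|z|^3t^{-2}),\qquad u=\kappa z^2t^{-4/3}.
\end{equation}
In particular $\nm g\le C\nu^3$.

Finally, introduce the spin angle by writing
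$$x=R(\theta)(a+\xi),\qquad\xi\perp Ja,\qquad x'=R(\theta)v.$$
Then $v=\xi'+\theta'J(a+\xi)$. Taking the inner product with $Ja$ gives
\begin{equation}\label{eq_theta}
\theta'\,\ip{J(a+\xi),Ja}=\ip{v,Ja}=\ip{Jx,x'}-\ip{J\xi,v}.
\end{equation}
In particular $\theta'=O(\nm v)$, and $w=(\xi,v)$ satisfies
\begin{equation}\label{eq_w}
w'=\cL w+O(|w|^2)+(0,R(-\theta)g),\qquad \cL(\xi,v)=(\Pi v,\,H\xi-\tfrac13v),
\end{equation}
where $\Pi$ is orthogonal projection onto $(Ja)^\perp$. The eigenvalues of $\cL$ are $-1/3$ and the roots of $\lambda^2+\lambda/3=\lambda_H$, with $\lambda_H$ a nonzero eigenvalue of $H$. None is purely imaginary or zero, so $\cL$ is hyperbolic.

\section{Flow near the Circle of Central Configurations}
We need solutions which stay near the circle regardless of what the triple does. To obtain them we modify the equations. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Multiply $g$, $F_b$ and $F_z$ by $\chi(r)\chi(|z|/\nu t^{2/3})$, and multiply the other forces in \eqref{eq_inner} by $1-\chi(8r)$. Solutions now exist as long as $w$ is small, and they always satisfy \eqref{eq_F} and $\nm g\le C\nu^3$. Nothing has changed in the region
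\begin{equation}\label{eq_region}
\tfrac14\le r\le1,\qquad|z|\le\nu t^{2/3}.
\end{equation}

Split $w=w^u+w^s$ into unstable and stable parts, with Euclidean norms that the linear flow strictly expands and contracts. Let $\cB=\{|w^u|\le\delta,\ |w^s|\le\delta\}$. For small $\delta$, and then small $\nu$, equation \eqref{eq_w} shows that $|w^u|'>0$ on the face $|w^u|=\delta$ and that $|w^s|'<0$ on the face $|w^s|=\delta$. So $\cB$ is an isolating block in the sense of Wa\.zewski and Conley.

The heights we want the third body to reach are given by
\begin{equation}\label{eq_A}
A(t)=t^{2/3}\sqrt{\eta_0(\tau)(2+\cos\omega\tau)},\qquad\tau=\log t.
\end{equation}
We have $A\to\infty$, $A/t^{2/3}\to0$ and $|(\log A)'|\le C$ for large $\tau$. Take $t_0\in2\pi\mathbb Z$, and put $\tau_0=\log t_0$ and $A_0=A(t_0)$. Consider the initial conditions
\begin{equation}\label{eq_init}
\theta=0,\quad w^s=0,\quad w^u=w_0,\quad b=\tfrac12-\nu,\quad\dot b=\frac i{4b},\quad z=h_0,\quad\dot z=0,
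\end{equation}
with parameters $|w_0|\le\delta$ and $h_0\in[A_0,(1+\sqrt\nu)A_0]$. A {\em continuum} is a nonempty compact connected set.

\begin{lemma}\label{lem_block}
There is a continuum $\cC_0$ of parameters, on which $h_0$ takes every value in its interval, whose solutions satisfy $w\in\cB$ for all $\tau\ge\tau_0$.
\end{lemma}
\begin{proof}
Let $\tau_*\le\infty$ be the first time at which $|w^u|=\delta$. The solution stays in $\cB$ until then. By the inequalities on the faces, $\tau_*$ is a continuous function of the parameters with values in $[\tau_0,\infty]$. Hence $\psi=e^{\tau_0-\tau_*}w^u(\tau_*)$, defined to be $0$ when $\tau_*=\infty$, is continuous. On the sphere $|w_0|=\delta$ it equals $w_0$.

Compose $w_0-\psi$ with the radial retraction onto the ball $|w_0|\le\delta$. This gives a continuous family of self-maps of the ball, indexed by $h_0$, whose fixed points are exactly the zeros of $\psi$. Browder's theorem \cite{Br} says that the fixed points of a continuous family of self-maps of a closed ball, indexed by a compact interval, contain a continuum which projects onto that interval.
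\end{proof}

\section{Motion of the Triple}
In this section all solutions come from $\cC_0$. We show that one of them follows the heights \eqref{eq_A}. Define the amplitude $\beta$ and the continuous phase $\ell$ of the binary by
$$r-\tfrac12=-\beta\cos\ell,\qquad\dot r=\beta\sin\ell,\qquad\beta(t_0)=\nu,\quad\ell(t_0)=t_0.$$
Let $L=b\wedge\dot b$, so that $L(t_0)=1/4$.

\begin{lemma}\label{lem_binary}
On any interval starting at $t_0$ on which $|\dot z|\le3$, we have
$$L=\tfrac14+O(\nu^3),\qquad\beta=\nu+O(\nu^2),\qquad\dot\ell=1+O(\nu).$$
\end{lemma}
\begin{proof}
By continuation, it suffices to prove this while $\beta\le2\nu$ and $|L|\le1$. Then $\dot L=b\wedge F_b$ and
$$\frac d{dt}\Big[\frac12|\dot b|^2-\frac m{4r}+\mu\Big(\frac12\dot z^2-\frac1{\sqrt{r^2+z^2}}\Big)\Big]=\dot b\cdot F_b+\mu\dot zF_z.$$
Both derivatives are $O(t^{-4/3})$, so both quantities vary by $O(t_0^{-1/3})=O(\nu^3)$. Therefore $\frac12\dot r^2+V(r)$ is constant up to $O(\nu^3)$, where
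$$V(r)=\frac1{32r^2}-\frac1{8r}=-\frac18+\frac12\Big(r-\frac12\Big)^2+O\Big(\Big|r-\frac12\Big|^3\Big).$$
This gives $\beta^2=\nu^2+O(\nu^3)$. Also $\ddot r=-V'(r)+O(\nu^3)=-(r-\frac12)+O(\nu^2)$, and so $\beta^2\dot\ell=\dot r^2-(r-\frac12)\ddot r=\beta^2+O(\nu^3)$.
\end{proof}

An {\em apex} is a time at which $\dot z=0$, and its {\em height} is $|z|$. A {\em crossing} is a time at which $z=0$. The next lemma is a Melnikov-type estimate for Sitnikov's mechanism: the phase of the binary at a crossing decides whether the third body escapes.

\begin{lemma}\label{lem_pass}
Suppose a solution has an apex of height $h\ge\nu^{-2}$ and satisfies $|\dot z|\le3$ up to that time. Then $z$ moves monotonically, with $|\dot z|<3$, through a transverse crossing $t_*$. It continues either to an apex of height $h^+$, at which $\ddot z\neq0$, or to infinity, in which case we put $h^+=\infty$. Both $t_*$ and $1/h^+$ depend continuously on the solution. Moreover,
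$$h^+=\infty\ \text{ if }\ \ell(t_*)\equiv\tfrac\pi2,\qquad h^+\le C/\nu\ \text{ if }\ \ell(t_*)\equiv-\tfrac\pi2\pmod{2\pi}.$$
\end{lemma}
\begin{proof}
Let $\cE=\frac12\dot z^2-1/\rho$. While $|\dot z|\le3$, Lemma~\ref{lem_binary} gives $r^2-\frac14=-\nu\cos\ell+O(\nu^2)$. By \eqref{eq_inner} and \eqref{eq_F}, on an interval where $z$ is monotone,
\begin{equation}\label{eq_dE}
\frac{d\cE}{dz}=\ddot z+\frac z{\rho^3}=-\frac32\nu\frac z{\rho^5}\cos\ell+O(\nu^2\rho^{-2}).
\end{equation}
Initially $\cE=O(\nu^2)$, so $\cE=O(\nu)$ until the next apex. Thus $|\dot z|\le2+O(\nu)<3$, and $\dot z$ can vanish only where $\rho\ge c/\nu$. Also
\begin{equation}\label{eq_kepler}
\ddot z=-(1+O(\nu))\,z\rho^{-3}\qquad\text{for }|z|\ge1.
\end{equation}
These facts give the stated description of the motion. Crossings and finite apexes vary continuously by the implicit function theorem. If $h^+=\infty$, nearby solutions rise arbitrarily high, so $1/h^+$ is continuous there too.

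Assume that $z$ is increasing, the other case being symmetric. Let $z_0(s)$ solve $\dot z_0=\sqrt{2/\rho(z_0)}$ with $z_0(0)=0$, and put $\rho_0=\rho(z_0)$. As $\nu\to0$ we have $z(t_*+s)\to z_0(s)$ and $\ell(t_*+s)-\ell(t_*)\to s$. The convergence is uniform over solutions and over bounded sets of $s$. Since $|z|\rho^{-5}$ is integrable in $z$, the total change of $\cE$ is $o(\nu)$ plus
$$-\frac{3\nu}2\int_{-\infty}^\infty\frac{z_0\dot z_0}{\rho_0^5}\cos(\ell(t_*)+s)\,ds=\nu\cM\sin\ell(t_*),\qquad\cM=\int_0^\infty\frac{\cos s}{\rho_0^3}\,ds.$$
Here we integrated by parts and used that $\rho_0$ is even.

We check that $\cM>0$. Since $\dot z_0\le2$, we have $\rho_0^{-3}\ge2\sqrt2$ on $[0,\frac14]$. So the integral over $[0,\frac\pi2]$ is at least $2\sqrt2\sin\frac14>0.69$. Since $\dot z_0\ge1$ while $\rho_0\le2$, we have $\rho_0(\frac\pi2)\ge\frac\pi2$. As $\rho_0^{-3}$ is decreasing, the second mean value theorem bounds the rest of the integral below by $-2(2/\pi)^3>-0.52$.

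If $\ell(t_*)\equiv\pi/2$, the final value of $\cE$ is positive, which is impossible at an apex. If $\ell(t_*)\equiv-\pi/2$, it is less than $-\nu\cM/2$. Since $\cE\ge-1/\rho$, this forces $h^+\le2/(\nu\cM)$.
\end{proof}

Consider the leg of such a motion between an apex of large height $h$ and an adjacent crossing. Integrating \eqref{eq_kepler} from the apex, and using \eqref{eq_dE} for $|z|\le1$, we get
$$\dot z^2=2(1+O(\nu))\big(1/\rho(z)-1/\rho(h)\big).$$
Substitute $|z|=hs$ and let $h\to\infty$ in the resulting integrals. It follows that there is $h_\nu\ge\nu^{-2}$ such that, for $h\ge h_\nu$,
\begin{equation}\label{eq_leg}
\int_{\rm leg}dt=(1+O(\nu))\frac{\pi h^{3/2}}{2\sqrt2},\qquad\int_{\rm leg}z^2\,dt=(1+O(\nu))\,\frac58h^2\int_{\rm leg}dt.
\end{equation}
We take $t_0$ so large that $h_\nu\le A(t)\le\frac12\nu t^{2/3}$ for all $t\ge t_0$.

\begin{proposition}\label{prop_shoot}
Some solution from $\cC_0$ has successive crossings $t_1<t_2<\dots\to\infty$, with exactly one apex between $t_k$ and $t_{k+1}$, of height
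$$h_k=(1+O(\sqrt\nu))A(t_k).$$
It satisfies $|\dot z|\le3$, stays in the region \eqref{eq_region}, and is a collision-free solution of the nine-body problem.
\end{proposition}
\begin{proof}
We use a standard fact: if the range of a continuous real function on a continuum contains a compact interval, then some subcontinuum is mapped onto that interval. Otherwise the cut wire theorem \cite[Theorem~5.2]{Na} would split the preimage of the interval into two disjoint closed sets, each missing the preimage of one endpoint. This would disconnect the continuum.

We construct continua $\cC_0\supset\cC_1\supset\cdots$ and numbers $A_k\ge h_\nu$ so that the following hold on $\cC_k$.
\begin{itemize}
\item The times $t_1,\dots,t_k$ and finite heights $h_0,\dots,h_k$ are defined and continuous, and $|\dot z|\le3$ up to the apex of height $h_k$.
\item The range of $h_k$ is $[A_k,(1+\sqrt\nu)A_k]$, and $A_k=(1+O(\nu))A(t_k)$.
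\item The range of $\ell(t_k)$ has length at most $\pi$.
\end{itemize}
For $k=0$ this is Lemma~\ref{lem_block}. Given $\cC_k$, Lemma~\ref{lem_pass} defines $t_{k+1}$ and $1/h_{k+1}$ as continuous functions on it. By Lemma~\ref{lem_binary} and \eqref{eq_leg},
$$\ell(t_{k+1})-\ell(t_k)=(1+O(\nu))\,c_kh_k^{3/2},$$
where $c_0=\pi/(2\sqrt2)$ and $c_k=2c_0$ for $k\ge1$. Compare two points at which $h_k$ takes its extreme values. We find that the range of $\ell(t_{k+1})$ has length at least
$$c_kA_k^{3/2}\big(\tfrac32\sqrt\nu-O(\nu)\big)-\pi>3\pi.$$
So $\ell(t_{k+1})$ maps some subcontinuum onto an interval $[2\pi N-\frac\pi2,2\pi N+\frac\pi2]$ with $N$ an integer.

Set $A_{k+1}=A(2\pi N)$. Since $\ell(t)=(1+O(\nu))t$, we have $A_{k+1}=(1+O(\nu))A(t_{k+1})$ on this subcontinuum. By Lemma~\ref{lem_pass}, the function $1/h_{k+1}$ takes on it both the value $0$ and a value at least $\nu/C>1/A_{k+1}$. So $h_{k+1}$ maps a further subcontinuum $\cC_{k+1}$ onto $[A_{k+1},(1+\sqrt\nu)A_{k+1}]$. This completes the induction.

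Choose a point of $\bigcap\cC_k$. By \eqref{eq_leg}, $t_k\to\infty$. On $[t_k,t_{k+1}]$ we have $|z|\le2A(t_k)\le\nu t^{2/3}$ and $r=\frac12+O(\nu)$. Thus \eqref{eq_region} holds and no collision occurs.
\end{proof}

\section{Completion of the Proofs}
Under hypothesis (a), Theorem~\ref{th_no} follows from Lemma~\ref{lem_length}. The limit of $x$ is a critical point of $\Phi$, and $Q/\nm Q=x/\nm x$ has finite arclength because $\nm x$ is bounded below. Under hypothesis (b), Lemma~\ref{lem_two} gives $\eta=O(1/t)=O(e^{-\tau})$, so (a) holds.

For Theorem~\ref{th_yes}, take the solution of Proposition~\ref{prop_shoot}. The symbol $o(\cdot)$ now refers to $\tau\to\infty$ with $\nu$ fixed. By \eqref{eq_leg}, $t_{k+1}/t_k-1=O(\eta_0^{3/4})\to0$. Hence $z^2t^{-4/3}=O(\eta_0)$ and $\eta=O(\eta_0)$. Since $\eta_0$ decays more slowly than any exponential, \eqref{eq_g} gives $g=O(\eta_0)$.

Let $\cG$ be the Green's function of the hyperbolic operator $\cL$. It is smooth except for a jump at $0$, and $|\cG(s)|\le Ce^{-2\lambda|s|}$ for some $\lambda>0$. Since $w$ is bounded and $w^s(\tau_0)=0$,
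\begin{equation}\label{eq_green}
w(\tau)=\int_{\tau_0}^\infty\cG(\tau-s)\,(w'-\cL w)(s)\,ds.
\end{equation}
We may assume that $|\eta_0'/\eta_0|\le\lambda$ for $\tau\ge\tau_0$. Put $W(\tau)=\sup_{s\ge\tau_0}|w(s)|e^{-\lambda|\tau-s|}$. By \eqref{eq_w},
$$|(w'-\cL w)(s)|\le C\big(\delta W(\tau)+\eta_0(\tau)\big)e^{\lambda|\tau-s|},$$
so \eqref{eq_green} gives $W\le C(\delta W+\eta_0)$. With $\delta$ chosen small at the outset, it follows that $w=O(\eta_0)$. In particular $x=R(\theta)(a+o(1))$ and the solution is clustered. Equations \eqref{eq_g} and \eqref{eq_w} now become
$$w'-\cL w=u\cdot(0,e)+o(\eta_0).$$

The function $u$ oscillates rapidly, and we replace it by its local average
$$\bar u=\tfrac58\kappa\,\eta_0(\tau)(2+\cos\omega\tau).$$
Let $I_k=[\log t_k,\log t_{k+1}]$. The lengths of these intervals tend to zero. By \eqref{eq_A}, \eqref{eq_leg} and Proposition~\ref{prop_shoot}, for large $k$,
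$$\int_{I_k}u\,d\tau=(1+O(\sqrt\nu))\int_{I_k}\bar u\,d\tau.$$
In \eqref{eq_green}, replacing $\cG(\tau-s)$ by one of its values on each $I_k$ causes an error $o(\eta_0(\tau))$. Indeed, $\cG$ is piecewise Lipschitz with a single jump, and the integrand is dominated by $C\eta_0(\tau)e^{-\lambda|\tau-s|}$. Also $\eta_0(s)/\eta_0(\tau)\to1$ when $s-\tau$ stays bounded. Finally, the convolution of $\cG$ with $(2+\cos\omega\tau)(0,e)$ is the periodic solution $(\xi_*,\xi_*')$ of Lemma~\ref{lem_loop}. We conclude that, for large $\tau$,
\begin{equation}\label{eq_response}
(\xi,v)=\tfrac58\kappa\,\eta_0(\tau)\big((\xi_*,\xi_*')+O(\sqrt\nu)\big).
\end{equation}

The total vertical angular momentum $\ip{JQ,\dot Q}+2mL$ is conserved, and $L$ is bounded. Hence
$$\ip{Jx,x'}=t^{-1/3}\ip{JQ,\dot Q}=o(\eta_0^2).$$
Inserting this and \eqref{eq_response} into \eqref{eq_theta}, we obtain for large $\tau$
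$$\theta'=-\Big(\frac{5\kappa}{8\nm a}\Big)^2\eta_0(\tau)^2\big(\ip{J\xi_*,\xi_*'}+O(\sqrt\nu)\big).$$
The periodic function $\ip{J\xi_*,\xi_*'}$ does not depend on $\nu$ and has nonzero mean. So if $\nu$ is small, the increments of $\theta$ over successive periods eventually have one sign and are comparable to $\eta_0^2$. Together with $\theta'=O(\eta_0^2)$, this proves (ii).

The speed of $x/\nm x$ is the norm of the component of $v$ orthogonal to $a+\xi$, divided by $\nm x$. The vector $\xi_*'$ is not always parallel to $a$, for otherwise $\xi_*\perp Ja$ would give $\ip{J\xi_*,\xi_*'}\equiv0$. By \eqref{eq_response}, for small $\nu$ the arclength covered in each period is comparable to $\eta_0$. This proves (i) and completes the proof of Theorem~\ref{th_yes}.

\section{Appendix}
Here we prove Proposition~\ref{prop_CC}. We use a ring of small co-orbital masses and solve for the masses in terms of the angles, as in \cite{RS}. After rescaling lengths, which affects neither (i) nor (ii), we may replace $\Phi$ by $\Phi_1=U+\frac12\nm x^2$. For $0<\alpha<\pi$ put
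$$\varphi=\frac1{2\sin(\alpha/2)},\qquad\psi=\frac1{2\cos(\alpha/2)},\qquad f=\varphi+\psi.$$
Then $f(\pi-\alpha)=f(\alpha)$, $f''>0$ and $f'=-(\varphi^3-\psi^3)\sin\alpha$.

Let $\alpha_1,\alpha_2,\alpha_3$ be the angles of an acute triangle. Set $n_k=-f'(\alpha_k)>0$ and $m_k=\epsilon n_k$. Below, $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$. On horizontal configurations, with $r_j=|y_j|$,
$$\frac{\Phi_1}{2\epsilon}=\sum n_j\Big(\frac1{r_j}+\frac{r_j^2}2\Big)+\epsilon\sum\Big(\frac{n_j^2}{4r_j}+\frac{n_in_j}{|y_i-y_j|}+\frac{n_in_j}{|y_i+y_j|}\Big).$$
The first sum has a nondegenerate minimum at $r_j=1$. Place $y_1,y_2,y_3,-y_1$ counterclockwise on the unit circle with successive gaps $\alpha_3,\alpha_1,\alpha_2$. With the masses held fixed, the angular part of the second sum is $\sum n_in_jf(\alpha_k)$, a function of the gaps with positive definite Hessian. The chosen gaps are a critical point subject to $\sum\alpha_k=\pi$, because $n_in_jf'(\alpha_k)=-n_1n_2n_3$ for each $k$.

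Divide the angular equations by $\epsilon$ and apply the implicit function theorem. For small $\epsilon>0$ we obtain a horizontal critical point $a$ whose horizontal Hessian has kernel spanned by $Ja$. The radial equations give $r_j=1+\epsilon s_j+O(\epsilon^2)$, where
\begin{equation}\label{eq_s}
6s_j=\tfrac12n_j+n_if(\alpha_k)+n_kf(\alpha_i).
\end{equation}
By symmetry, $a$ is a CC of all seven masses and $H$ splits into horizontal and vertical blocks.

The vertical block is the quadratic form
$$\zeta_0^2+2\sum m_j\Big(\zeta_j^2-\frac{(\zeta_j-\zeta_0)^2}{r_j^3}\Big)-2\sum m_im_j\Big(\frac1{|a_i-a_j|^3}+\frac1{|a_i+a_j|^3}\Big)(\zeta_i-\zeta_j)^2.$$
Since $\zeta_0=-2\epsilon\sum n_j\zeta_j$, it equals $2\epsilon^2Z+O(\epsilon^3)$, where
$$Z=3\sum n_js_j\zeta_j^2-2\Big(\sum n_j\zeta_j\Big)^2-\sum n_in_j(\varphi^3+\psi^3)(\alpha_k)\,(\zeta_i-\zeta_j)^2.$$
For the equilateral triangle we have $n_1=n_2=n_3$, $3s_j=n_1(\frac54+\frac1{\sqrt3})<2n_1$ and $\varphi^3+\psi^3>1$. The identity $(\sum\zeta_j)^2+\sum(\zeta_i-\zeta_j)^2=3\sum\zeta_j^2$ then gives $Z\le-n_1^2\sum\zeta_j^2$. Thus $\det Z$ is an analytic function of the angles which is not identically zero.

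To check (ii), write $e=cy$ at the outer body with position $y$, where $c=\frac32|y|^{-5}$. We have $\ip{He,Je}=D^2U(e,Je)$, and the interactions with the center contribute nothing. Take two outer bodies $y,\tilde y$ with masses $M,\tilde M$, and let $D=y-\tilde y$ and $X=cy-\tilde c\tilde y$. Their contribution is $3M\tilde M(D\cdot X)(D\cdot JX)/|D|^5$, where
\begin{align*}
D\cdot X&=\tfrac12(c+\tilde c)|D|^2+\tfrac12(c-\tilde c)(|y|^2-|\tilde y|^2),\\
D\cdot JX&=(\tilde c-c)\,y\wedge\tilde y.
\end{align*}
Summed over all pairs of bodies, the first term of $D\cdot X$ gives $-\frac32$ times the sum over the bodies of $c^2$ multiplied by the torque on that body. These torques vanish at a CC. Therefore
$$\ip{He,Je}=-\frac32\sum_{\{y,\tilde y\}}M\tilde M(c-\tilde c)^2(|y|^2-|\tilde y|^2)\frac{y\wedge\tilde y}{|D|^5}.$$
Expanding in $\epsilon$, this is a nonzero numerical multiple of $\epsilon^5n_1n_2n_3\Sigma$, plus $O(\epsilon^6)$, where
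$$\Sigma=\sum(s_i-s_j)^3\,\Psi(\alpha_k),\qquad\Psi=\frac{\varphi^5-\psi^5}{\varphi^3-\psi^3}.$$

The function $\Sigma$ extends continuously to the right triangle $(\alpha_1,\alpha_2,\alpha_3)=(\frac\pi6,\frac\pi3,\frac\pi2)$. There, using \eqref{eq_s} for the third column, we find:
$$\begin{array}{c|cccc}
k&n_k&f(\alpha_k)&6s_k&\Psi(\alpha_k)\\ \hline
1&5/\sqrt2&\sqrt6&2.756\ldots&19/5\\
2&\sqrt3/2-1/6&1+1/\sqrt3&5.349\ldots&1.158\ldots\\
3&0&\sqrt2&7.289\ldots&5/6
\end{array}$$
So $6(s_2-s_3)>-2$, $6(s_3-s_1)>4$ and $6(s_1-s_2)>-3$. It follows that
$$216\,\Sigma>-8\cdot4+64-27>0.$$

The functions $\det Z$ and $\Sigma$ are analytic on the connected set of acute triangles, and neither vanishes identically. Choose a triangle at which both are nonzero, and then take $\epsilon$ small. Both (i) and (ii) hold. \qed

\end{document}
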